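\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bm}{\boldsymbol{m}}
\newcommand{\step}[1]{\medskip\noindent\underline{$\triangleright$ \emph{#1}}}

\begin{document}

\title[NLS with a multiplicative potential in $H^1(\T^d)$]{Dynamics of nonlinear Schr\"odinger equations with a multiplicative potential in $H^1(\T^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

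\begin{abstract}
We consider cubic and quintic Schr\"odinger equations with a multiplicative potential on $\T^d$, $2\le d\le4$, up to and including the energy-critical cases. For almost every potential, we prove that all solutions of size $\eps$ in the energy space almost preserve the action of each linear mode for times $\eps^{-r}$, with $r$ arbitrarily large. Following an idea of Bernier, Gr\'ebert and Robert, we replace the algebra property by Strichartz estimates over one period of the free flow. We implement it on the return map, so that no information on the eigenfunctions is needed. The small divisors are controlled by showing that the spectrum modulo $1$ has a countable closure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When the linear frequencies of a Hamiltonian PDE are non-resonant, the Birkhoff normal form method predicts that the linear modes of a small solution exchange almost no energy for very long times. For the nonlinear Schr\"odinger equation on $\T^d$, $d\geq2$, this is usually proved after adding a \emph{convolution} potential, which moves the frequencies and keeps the Fourier basis. The physical model has a \emph{multiplicative} potential. It is much harder to treat, because neither its eigenvalues nor its eigenfunctions are explicit, and some of them are far from the free ones at arbitrarily high energy.

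In this paper we treat multiplicative potentials, and we do so in the energy space. Our starting point is \cite{BGR}, where it is shown on the circle that Strichartz estimates can take the place of the algebra property in a normal form. We give this idea a form that uses no basis and loses no derivative, and we combine it with a description of the spectrum modulo $1$.

\subsection{Main results and comments}
We consider
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu=-\Delta u+Vu+a|u|^2u+b|u|^4u,\qquad x\in\T^d=(\R/2\pi\Z)^d,
\end{equation}
where $d\in\{2,3,4\}$, $a,b\in\R$, and $b=0$ if $d=4$. The potential belongs to the separable Banach space $\A$ of real functions $V=\sum_{m\in\Z^d}\widehat V(m)e^{im\cdot x}$ such that
$$\|V\|_\A:=\sum_{m\in\Z^d}\langle m\rangle|\widehat V(m)|<\infty.$$
We denote by $\lambda_1\le\lambda_2\le\cdots$ the eigenvalues of $L=-\Delta+V$, and by $(f_j)_{j\ge1}$ an associated real orthonormal basis of $L^2$. We set $u_j=\int uf_j\,\dd x$ and $c=1+\|V\|_{L^\infty}$. We equip $\Hs=H^1(\T^d;\C)$ with the following norm, equivalent to the usual one, and symplectic form:
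$$\|u\|^2=\sum_{j\ge1}(\lambda_j+c)|u_j|^2,\qquad \Omega(u,v)=\Re\int_{\T^d}iu\,\overline v\,\dd x.$$
Both are preserved by $U:=e^{-2\pi iL}$.

The solutions we study are given by the following consequence of \cite{HTT11,KV16}, proved in section \ref{sec:gwp}.

\begin{proposition}\label{prop:gwp}
Let $V\in\A$. If $\|u(0)\|$ is small enough, the fixed point argument of section \ref{sec:gwp} provides a global solution $u\in C(\R;\Hs)$ of \eqref{NLS}, and
\begin{equation}\label{eq:norm}
\sup_{t\in\R}\big|\|u(t)\|^2-\|u(0)\|^2\big|\lesssim\|u(0)\|^4.
\end{equation}
Moreover, the return map $\Psi:u(0)\mapsto u(2\pi)$ is smooth near the origin of $\Hs$, it preserves $\Omega$, and $\Psi(u)=Uu+O(\|u\|^3)$.
\end{proposition}

Our assumption on the frequencies is the following.

\begin{definition}\label{def:nr}
Let $z_j=e^{-2\pi i\lambda_j}$. For $k\geq1$, let $\Sigma_k$ be the closure of $\{z_j: j\ne k\}$, and let $G_k$ be the set of finite products of elements of $\Sigma_k$ and of their inverses. The potential $V$ is \emph{non-resonant} if $z_k^m\notin G_k$ for all $k\ge1$ and all $m\in\Z\setminus\{0\}$.
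\end{definition}

In particular the eigenvalues are then simple. By compactness, the condition means that, for given $k$ and $q$, the numbers
$$m\lambda_k\pm\lambda_{j_1}\pm\dots\pm\lambda_{j_l},\qquad 1\le|m|\le q,\quad l\le q,\quad j_1,\dots,j_l\ne k,$$
stay at a positive distance from $\Z$, however large the indices $j_i$ are. It is a qualitative variant of the strong non-resonance conditions of \cite{BG21,BGR}.

\begin{theorem}\label{thm:main}
Let $V\in\A$ be non-resonant. For all $k\ge1$ and $r\ge1$ there exist $\eps_0,C>0$ such that, if $\eps:=\|u(0)\|\le\eps_0$, the solution of \eqref{NLS} satisfies
$$|t|\le\eps^{-r}\quad\Longrightarrow\quad\big||u_k(t)|^2-|u_k(0)|^2\big|\le C\eps^4.$$
\end{theorem}

The assumption is almost always satisfied.

\begin{proposition}\label{prop:random}
Let $V$ be a random potential which belongs to $\A$ almost surely, and whose coefficients in the real trigonometric basis are independent and have densities. Then $V$ is almost surely non-resonant.
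\end{proposition}

The laws are otherwise arbitrary: $V$ may be large or small, analytic or of finite regularity. Combining the theorem with \eqref{eq:norm}, we control all the modes at once.

\begin{corollary}\label{cor:all}
Let $V\in\A$ be non-resonant and $K,r\ge1$. There exist $\eps_0,C>0$ such that, if $\eps:=\|u(0)\|\le\eps_0$ and $|t|\le\eps^{-r}$, then
\begin{equation}\label{eq:all}
\sum_{j\ge1}(\lambda_j+c)\big||u_j(t)|^2-|u_j(0)|^2\big|\le C\eps^4+2\sum_{j>K}(\lambda_j+c)|u_j(0)|^2.
\end{equation}
In particular, for every $\phi\in H^1$ and every $r$, the solution with datum $\eps\phi$ stays at distance $o(\eps)$ in $H^1$ from the torus $\{v:|v_j|=\eps|\phi_j|\text{ for all }j\}$ for $|t|\le\eps^{-r}$, as $\eps\to0$.
\end{corollary}

\subsubsection{Comments}
\begin{itemize}
\item No initial datum is excluded, and the regularity does not depend on $r$. Without normal form, one only knows that the actions vary by $o(\eps^2)$ for $|t|\ll\eps^{-2}$.
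\item For the quintic equation on $\T^3$ and the cubic equation on $\T^4$, $H^1$ is the scaling-critical space. We are not aware of an earlier normal form result for these equations at this regularity, for any kind of potential.
\item Taking $\phi=f_k$ shows that every excited state is orbitally stable in the energy space for super-polynomial times. For $k\geq2$ this does not follow from the conservation of mass and energy.
\item Some assumption on $V$ is necessary. For $V=0$, the resonances of the cubic equation on $\T^2$ move energy between Fourier modes on the time scale $\eps^{-2}$, and they produce cascades \cite{CKSTT,Che26}.
\item The proof of Proposition \ref{prop:random} is qualitative. So we do not know how $\eps_0$ depends on $k$ and $r$, and we obtain no explicit time like that of \cite{BGR}. We make no claim about the $H^s$ norms for $s>1$, nor about irrational tori.
\end{itemize}

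\subsubsection{Related literature}
Birkhoff normal forms for PDEs go back to \cite{Bou96,Bam03,BG06}. In \cite{BG06}, multiplicative potentials are treated in dimension one and convolution potentials in any dimension. Long time bounds are now available on general tori \cite{BFM} and on compact manifolds \cite{BBGI}; see also \cite{YL26} for recent results on the circle. In \cite{BG06,BFM,BBGI}, reaching the time $\eps^{-r}$ requires a regularity that grows with $r$.

At fixed low regularity, the closest results are the following. Bernier and Gr\'ebert \cite{BG21} control the low actions in the energy space for multiplicative potentials in dimension one, and for convolution potentials in dimension two. In \cite{BG22} they reach any dimension, for $s>d/2$ and special convolution potentials. The Klein--Gordon equation on the sphere is studied in \cite{BGRi}. Finally, \cite{BGR} treats the quintic equation in $H^s(\T)$ for $s>2/5$, with both kinds of potentials, building on \cite{Bou04}. To our knowledge, the problem was open for multiplicative potentials in dimension $d\ge2$, and for $H^1$ data in dimension $d\ge3$.

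We use several other known ideas. Normalizing a symplectic map rather than a Hamiltonian is classical; for PDEs it appears in the study of splitting methods \cite{FGP}. The averages of $V$ over subtori are known to govern the high energy behavior of $L$ \cite{FKT,AM,BLM}, and we find them by the limit operator technique \cite{LS}. The generic simplicity of eigenvalues, and the fact that crossings have codimension two, are in \cite{Uhl,Tey}. Generic independence is proved by analytic continuation to a model configuration in \cite{PS,MS}. We include proofs of the versions we need.

\subsection{Sketch of proof}
\subsubsection{General strategy}
A normal form procedure requires a class of Hamiltonians that is stable by Poisson brackets and by the resolution of cohomological equations. The nonlinearity of \eqref{NLS} does not map $H^1$ to itself, so the usual classes are not available. In \cite{BGR}, a polynomial $P$ is measured through its restrictions to the level sets of the resonance function,
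$$\Pi_lP(u)=\frac1{2\pi}\int_0^{2\pi}e^{ilt}P(e^{it\Delta}u)\,\dd t,\qquad l\in\Z.$$
These averages over one period are controlled by Strichartz estimates even when $P$ is not, and the control survives all the steps of the procedure. The implementation in \cite{BGR} takes absolute values of the coefficients in the eigenbasis, and it loses a small power of a frequency cutoff. The first feature requires precise information on the eigenfunctions. The second is an obstacle at critical regularity.

\subsubsection{Normal form of the return map}
We integrate over one period before normalizing. The Taylor coefficients of $\Psi$ are iterated averages of the above type. For instance, when $V=0$, its first nonlinear term is a multiple of the Hamiltonian vector field of $\Pi_0P$, where $P$ is the lowest order part of the potential energy. By the critical Strichartz estimates, all these coefficients are \emph{bounded} polynomial maps on $H^1$. This class is stable by composition. The cohomological equation becomes
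$$U^{-1}\circ\chi\circ U-\chi=X,$$
and we solve it by locating the spectrum of the left-hand side, without expanding $X$ in any basis.

\subsubsection{Small divisors}
The free frequencies are integers, so one may hope that the $\lambda_j$ fill only a small part of $\R/\Z$. We prove that each of their accumulation points modulo $1$ is an eigenvalue of $-\Delta+V_\Lambda$, where $V_\Lambda$ keeps the Fourier modes of $V$ lying in a lattice $\Lambda$ of rank less than $d$. Hence there are only countably many relations to exclude. Each of them involves finitely many lattices. We break it with a rapidly oscillating perturbation of $V$ whose Fourier modes avoid these lattices, and which acts on the $\lambda_j$ at second order.

\section{A Birkhoff normal form theorem for symplectic maps}\label{sec:bnf}

In this section $V$ is non-resonant and $k\geq 1$ is fixed. We denote by $\Pi$ the orthogonal projector on $\C f_k$, and we set
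$$I(u)=|u_k|^2,\qquad R_\theta=e^{-i\theta\Pi}.$$
The rotations $R_\theta$ commute with $U$ and preserve $\|\cdot\|$ and $\Omega$. The spectrum of $U$ on $\ker\Pi\subset\Hs$ is $\Sigma_k$.

\subsection{Functional setting}
All nonlinear maps are defined near the origin of $\Hs$, fix the origin, and are smooth in the real sense. Such a map is \emph{symplectic} if its differential preserves $\Omega$ at every point. We write $O_n$ for a smooth map of size $O(\|u\|^n)$.

\subsubsection{Polynomial vector fields}
For $n\ge2$, let $\mathcal V_n$ be the real Banach space of continuous homogeneous polynomial maps $X:\Hs\to\Hs$ of degree $n$ such that
\begin{equation}\label{eq:sp}
\Omega(\dd X(u)v,w)+\Omega(v,\dd X(u)w)=0\qquad\text{for all }u,v,w\in\Hs.
\end{equation}
If $A$ is $U$ or $R_\theta$, the pull-back $A^\sharp X=A^{-1}\circ X\circ A$ is an isometry of $\mathcal V_n$.

\begin{lemma}\label{lem:flow}
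Let $n\ge2$.
\begin{enumerate}
\item[(i)] If $X\in\mathcal V_n$, its time one flow $\Phi_X$ is symplectic and $\Phi_X=\mathrm{Id}+X+O_{n+1}$.
\item[(ii)] If a symplectic map has the form $\mathrm{Id}+X+O_{n+1}$, with $X$ a continuous homogeneous polynomial of degree $n$, then $X\in\mathcal V_n$.
\item[(iii)] If $Z\in\mathcal V_n$ and $R_\theta^\sharp Z=Z$ for all $\theta$, then $I\circ\Phi_Z=I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flow exists up to time one near the origin by the Cauchy--Lipschitz theorem. By \eqref{eq:sp}, $\Omega$ is constant along pairs of solutions of the linearized equation. This gives (i). For (ii), identify the terms of degree $n-1$ in $u$ in the identity expressing that the map is symplectic.

For (iii), set $h(u)=\Omega(Z(u),u)$. By \eqref{eq:sp} and Euler's identity $\dd Z(u)u=nZ(u)$, we have $\dd h(u)v=(n+1)\Omega(Z(u),v)$. Since $h\circ R_\theta=h$, it follows that
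$$0=\Omega(Z(u),i\Pi u)=\Re\int Z(u)\overline{\Pi u}\,\dd x=\tfrac12\,\dd I(u)Z(u).\qedhere$$
\end{proof}

\subsubsection{The cohomological equation}
\begin{lemma}\label{lem:coho}
Let $X\in\mathcal V_n$ and $Z=\frac1{2\pi}\int_0^{2\pi}R_\theta^\sharp X\,\dd\theta$. There exists $\chi\in\mathcal V_n$ such that $U^\sharp\chi-\chi=X-Z$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the space of bounded real $n$-linear maps $\Hs^n\to\Hs$. It is a complex Banach space, the scalars acting on the values. We identify $\mathcal V_n$ with a closed real subspace of symmetric elements of $\mathcal L$. The pull-backs extend to isometries of $\mathcal L$.

We split each argument, and the value, along $\Hs=\C f_k\oplus\ker\Pi$. We also split the dependence on each argument into a complex-linear and an antilinear part. This writes $\mathcal L$ as a finite direct sum of blocks $\mathcal B$, invariant by the pull-backs. A block consists of the bounded maps
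$$B:E_1\times\dots\times E_n\to E_0,\qquad E_j\in\{\C f_k,\ker\Pi\},$$
that are linear in some prescribed arguments and antilinear in the others. Set $s_j=1$ for a linear argument, $s_j=-1$ for an antilinear one, and $s_0=-1$. Let $m$ be the sum of the $s_j$ over the indices $0\le j\le n$ such that $E_j=\C f_k$. Then $R_\theta^\sharp=e^{-im\theta}$ on $\mathcal B$. Therefore $X-Z$ belongs to the sum $\mathcal L'$ of the blocks with $m\ne0$.

On $\mathcal B$ we have $U^\sharp=A_0A_1\cdots A_n$, where $A_0B=U^{-1}B$ and, for $j\geq1$, $A_j$ composes the $j$-th argument with $U$. These operators commute. For $j\ge1$ and $z\in\C$, the operator $A_j-z$ composes the $j$-th argument with $U-z$ if $s_j=1$, and with $U-\overline z$ if $s_j=-1$. Arguing in the same way for $A_0$, we get
$$\sigma(A_j)\subset\{z^{s_j}:z\in\sigma(U|_{E_j})\},\qquad 0\le j\le n.$$
The spectrum of a product of commuting bounded operators is contained in the product of their spectra. Hence $\sigma(U^\sharp|_{\mathcal B})\subset z_k^mG_k$. By Definition \ref{def:nr}, $1-U^\sharp$ is invertible on $\mathcal L'$, and we can set
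$$\chi=-(1-U^\sharp)^{-1}(X-Z)=-\lim_{\rho\to1^-}\sum_{l\ge0}\rho^l(U^\sharp)^l(X-Z).$$
The last expression shows that $\chi\in\mathcal V_n$, since this space is closed and invariant by $U^\sharp$.
\end{proof}

\subsection{Birkhoff normal form}
\begin{theorem}\label{thm:bnf}
Let $\Psi=U+O_3$ be a symplectic map. For every $n\ge2$ there exist symplectic maps $\tau=\mathrm{Id}+O_3$ and $\mathcal Z=\mathrm{Id}+O_3$ such that
$$\tau^{-1}\circ\Psi\circ\tau=U\circ\mathcal Z+O_{n+1}\qquad\text{and}\qquad I\circ\mathcal Z=I.$$
\end{theorem}

\begin{proof}
For $n=2$ we take $\tau=\mathcal Z=\mathrm{Id}$. Assume the result at order $n$, and set $\Psi_n=\tau^{-1}\circ\Psi\circ\tau$.

\step{Step 1: the term to be removed.} The map $\mathcal Z^{-1}\circ U^{-1}\circ\Psi_n$ is symplectic and equals $\mathrm{Id}+O_{n+1}$. By Taylor's formula and Lemma \ref{lem:flow}(ii), it equals $\mathrm{Id}+X+O_{n+2}$ with $X\in\mathcal V_{n+1}$. Thus
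$$\Psi_n=U\circ(\mathcal Z+X)+O_{n+2}.$$

\step{Step 2: the new variables.} Let $Z$ and $\chi$ be given by Lemma \ref{lem:coho}. Since $\Psi_n=U+O_3$,
\begin{align*}
\Phi_\chi^{-1}\circ\Psi_n\circ\Phi_\chi&=\Psi_n+U\circ\chi-\chi\circ U+O_{n+2}\\
&=U\circ(\mathcal Z+X+\chi-U^\sharp\chi)+O_{n+2}\\
&=U\circ(\mathcal Z+Z)+O_{n+2}\\
&=U\circ\mathcal Z\circ\Phi_Z+O_{n+2}.
\end{align*}
By Lemma \ref{lem:flow}, the maps $\tau\circ\Phi_\chi$ and $\mathcal Z\circ\Phi_Z$ have the required properties at order $n+1$.
\end{proof}

\subsection{Dynamical corollary}
\begin{corollary}\label{cor:dyn}
Under the same assumptions, for every $n\ge2$ there is a function $J$, defined near the origin, such that
$$|J(u)-I(u)|\lesssim\|u\|^4\qquad\text{and}\qquad|J(\Psi(u))-J(u)|\lesssim\|u\|^{n+2}.$$
\end{corollary}

\begin{proof}
Take $J=I\circ\tau^{-1}$. The first bound holds because $\tau^{-1}=\mathrm{Id}+O_3$ and $I$ is a bounded quadratic form. With $v=\tau^{-1}(u)$, we have
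$$J(\Psi(u))=I\big(U\mathcal Z(v)+O(\|v\|^{n+1})\big)=I(v)+O(\|v\|^{n+2}),$$
since $U$ and $\mathcal Z$ preserve $I$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Control of one action}
The function $\overline{u(-t)}$ solves the same equation and $f_k$ is real, so we may assume that $t\ge0$. By \eqref{eq:norm}, $\|u(t)\|\le2\eps$ for all $t$ if $\eps$ is small enough. We apply Corollary \ref{cor:dyn} to the return map of Proposition \ref{prop:gwp}, with an integer $n\ge r+2$. For every integer $0\le l\le\eps^{-r}$,
$$|I(u(2\pi l))-I(u(0))|\lesssim\eps^4+l\eps^{n+2}\lesssim\eps^4.$$
It remains to fill in the intermediate times. The nonlinearity $g(u)=a|u|^2u+b|u|^4u$ maps $H^1$ to $H^{-1}$ by the Sobolev embedding, and $i\partial_tu_k=\lambda_ku_k+\int g(u)f_k\,\dd x$. Hence $|\partial_tI(u(t))|\lesssim\eps^4$, and $I$ varies by $O(\eps^4)$ on each interval $[2\pi l,2\pi(l+1)]$. This proves the theorem.

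\subsection{Control of all the actions}
Set $\delta_j=(\lambda_j+c)(|u_j(t)|^2-|u_j(0)|^2)$. Theorem \ref{thm:main} gives $\sum_{j\le K}|\delta_j|\lesssim\eps^4$, and \eqref{eq:norm} gives $|\sum_{j\ge1}\delta_j|\lesssim\eps^4$. Hence $|\sum_{j>K}\delta_j|\lesssim\eps^4$. Summing the inequality
$$|\delta_j|\le\delta_j+2(\lambda_j+c)|u_j(0)|^2$$
over $j>K$ proves \eqref{eq:all}.

The square of the distance from $u(t)$ to the torus of Corollary \ref{cor:all} is
$$\sum_{j\geq1}(\lambda_j+c)(|u_j(t)|-|u_j(0)|)^2\le\sum_{j\geq1}|\delta_j|.$$
We apply \eqref{eq:all} with $r+1$ in place of $r$, divide by $\eps^2$, and let $\eps\to0$ and then $K\to\infty$. This proves the last assertion of the corollary.

\section{Small divisor estimates}\label{sec:sd}
This section proves Proposition \ref{prop:random}. We now write $\lambda_j(V)$ to show the dependence on the potential. By the min-max principle, $\lambda_j$ is $1$-Lipschitz for the $L^\infty$ norm.

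\subsection{The spectrum modulo 1}
By a \emph{lattice} we mean the intersection of $\Z^d$ with a linear subspace of $\R^d$. There are countably many lattices, and a strict inclusion between two of them lowers the rank. A lattice is \emph{proper} if it is not $\Z^d$. We set
$$V_\Lambda=\sum_{m\in\Lambda}\widehat V(m)e^{im\cdot x},\qquad U_\Lambda=e^{-2\pi i(-\Delta+V_\Lambda)}.$$
In this subsection all operators act on $L^2(\T^d)$, which we identify with $\ell^2(\Z^d)$ through the orthonormal Fourier basis $(e_\xi)$.

\begin{proposition}\label{prop:ess}
Let $V\in\A$. Every point of the essential spectrum of $U$ is equal to $e^{-2\pi i\lambda_j(V_\Lambda)}$ for some $j\geq1$ and some proper lattice $\Lambda$.
\end{proposition}

Since $e^{2\pi i\Delta}=\mathrm{Id}$, the Dyson series reads
\begin{equation}\label{eq:dyson}
U_\Lambda e_\xi=\sum_{q\ge0}(-i)^q\sum_{m_1,\dots,m_q\in\Lambda}\Big(\prod_{j=1}^q\widehat V(m_j)\Big)\,c_q(\omega_1,\dots,\omega_q)\,e_{\xi+m_1+\dots+m_q},
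\end{equation}
where
\begin{gather*}
c_q(\omega)=\int_{0<t_1<\dots<t_q<2\pi}e^{i\omega\cdot t}\,\dd t,\\
\omega_j=2\xi\cdot m_j+|m_1+\dots+m_j|^2-|m_1+\dots+m_{j-1}|^2.
\end{gather*}
The series converges absolutely, uniformly in $\xi$, because $|c_q|\le(2\pi)^q/q!$. We also need to localize quasimodes in frequency.

\begin{lemma}\label{lem:loc}
There is $C_V>0$ with the following property. Let $\Lambda$ be a lattice, $z\in\C$, $R\ge1$, and let $f$ be a unit vector. There exist $\xi\in\operatorname{supp}\widehat f$ and a unit vector $h$, with Fourier support in $\xi+[-2R,2R]^d$, such that
$$\|(U_\Lambda-z)h\|_{L^2}\le\|(U_\Lambda-z)f\|_{L^2}+C_V/R.$$
\end{lemma}

\begin{proof}
Fix $\varphi\in C_c^\infty((-1,1)^d)$ with $\|\varphi\|_{L^2}=1$. For $y\in\R^d$, let $\varphi_y$ be the Fourier multiplier with symbol $\varphi((\cdot-y)/R)$. For a family $(v_y)$ of functions, write $N(v_y)^2=R^{-d}\int_{\R^d}\|v_y\|_{L^2}^2\,\dd y$. For every $v\in L^2$, Plancherel's identity gives
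$$N(\varphi_yv)=\|v\|_{L^2},\qquad N\big([\varphi_y,e^{im\cdot x}]v\big)\le\frac{|m|}R\|\nabla\varphi\|_{L^2}\|v\|_{L^2}.$$
With $L_\Lambda=-\Delta+V_\Lambda$, Duhamel's formula gives
$$[\varphi_y,U_\Lambda]=-i\int_0^{2\pi}e^{-i(2\pi-t)L_\Lambda}[\varphi_y,V_\Lambda]e^{-itL_\Lambda}\,\dd t.$$
By Minkowski's inequality, $N([\varphi_y,U_\Lambda]f)\le C_V/R$, with $C_V=1+2\pi\|\nabla\varphi\|_{L^2}\|V\|_\A$. Consequently
$$N\big((U_\Lambda-z)\varphi_yf\big)\le\big(\|(U_\Lambda-z)f\|_{L^2}+C_V/R\big)\,N(\varphi_yf).$$
So, for some $y$ with $\varphi_yf\neq0$, the vector $h=\varphi_yf/\|\varphi_yf\|_{L^2}$ satisfies the required bound. We take for $\xi$ any point of its Fourier support.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ess}]
The operator $U_\Lambda$ preserves each space $\ell^2(\xi_0+\Lambda)$. We call its restrictions to these spaces its \emph{fibers}.

\step{Step 1: there are finitely many fibers.} In \eqref{eq:dyson}, the $\omega_j$ do not change if we add to $\xi$ an element of $\Lambda^\perp\cap\Z^d$. Moreover $\Lambda+(\Lambda^\perp\cap\Z^d)$ has finite index in $\Z^d$. So there are finitely many fibers up to unitary equivalence, and $\sigma(U_\Lambda)$ is the union of their spectra.

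\step{Step 2: approximate descent.} Let $z$ belong to the essential spectrum of the fiber of $U_\Lambda$ on $\ell^2(\xi_0+\Lambda)$, and fix $R\ge1$. We claim that there is a lattice $\Lambda_R\subsetneq\Lambda$ such that
\begin{equation}\label{eq:approx}
\operatorname{dist}(z,\sigma(U_{\Lambda_R}))\le C_V/R.
\end{equation}
By Weyl's criterion, there are unit vectors $v_n\in\ell^2(\xi_0+\Lambda)$, with Fourier support in $\{|\xi|>n\}$, such that $(U_\Lambda-z)v_n\to0$. Lemma \ref{lem:loc} provides points $\xi_n\in\xi_0+\Lambda$ with $|\xi_n|>n$, and unit vectors $h_n$ with Fourier support in $\xi_n+[-2R,2R]^d$, such that
$$\limsup_{n\to\infty}\|(U_\Lambda-z)h_n\|_{L^2}\le C_V/R.$$
After a diagonal extraction, for each $m\in\Lambda$ the sequence $|\xi_n\cdot m|$ either is bounded or tends to infinity. The $m\in\Lambda$ for which it is bounded form a lattice $\Lambda_R$. We have $\Lambda_R\neq\Lambda$, because $\xi_n-\xi_0$ is an unbounded sequence in $\Lambda$.

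Fix $\eta\in\Z^d$. The vector $(U_\Lambda-U_{\Lambda_R})e_{\xi_n+\eta}$ is the part of \eqref{eq:dyson} in which some $m_j$ is not in $\Lambda_R$. For each such term $|\omega_j|\to\infty$, so $c_q(\omega)\to0$ by the Riemann--Lebesgue lemma. By dominated convergence this vector tends to $0$. Only finitely many $\eta$ occur in $h_n$, so $(U_\Lambda-U_{\Lambda_R})h_n\to0$. Since $U_{\Lambda_R}$ is unitary, \eqref{eq:approx} follows.

\step{Step 3: exact descent.} Along a sequence $R\to\infty$, the indicator functions of the $\Lambda_R$ converge pointwise to that of a set $\Lambda'\subset\Lambda$. This set is a subgroup, and it contains $m\in\Z^d$ as soon as it contains a nonzero multiple of $m$. So it is a lattice. It is not $\Lambda$, since otherwise $\Lambda_R$ would contain a basis of $\Lambda$ for large $R$. By dominated convergence and Duhamel's formula,
$$\|U_{\Lambda_R}-U_{\Lambda'}\|_{L^2\to L^2}\le2\pi\|V_{\Lambda_R}-V_{\Lambda'}\|_{L^\infty}\longrightarrow0.$$
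By \eqref{eq:approx}, $z\in\sigma(U_{\Lambda'})$.

\step{Step 4: conclusion.} Let $z$ be in the essential spectrum of $U=U_{\Z^d}$. By Step 3, $z\in\sigma(U_\Lambda)$ for some proper lattice $\Lambda$. We choose such a lattice of minimal rank. By Step 1, $z$ is in the spectrum of a fiber of $U_\Lambda$. By Step 3 and minimality, it is not in the essential spectrum of this fiber. So $z$ is an eigenvalue of $U_\Lambda$, and these eigenvalues are the numbers $e^{-2\pi i\lambda_j(V_\Lambda)}$.
\end{proof}

\subsection{Negligible sets of potentials}
We say that a subset of $\A$ is \emph{negligible} if it is covered by countably many Borel sets $\mathcal N$ with the following property: there is a finite dimensional space $\mathcal E$ of real trigonometric polynomials such that $\mathcal N$ meets every translate of $\mathcal E$ in a Lebesgue null set.

By Fubini's theorem, we may enlarge $\mathcal E$ so that it is spanned by elements of the trigonometric basis. Conditioning on the other coefficients, we see that negligible sets have probability zero for every law as in Proposition \ref{prop:random}. Some Gaussian laws of this kind have full support in $\A$, so negligible sets have empty interior.

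Since $\A$ is separable, a set is negligible if each of its points has a neighborhood in which it is negligible. We use this remark repeatedly.

\begin{lemma}\label{lem:zero}
The zero set of a real analytic function $G\not\equiv0$ on a connected open subset of $\A$ is negligible.
\end{lemma}

\begin{proof}
At any zero $V$, some derivative $\dd^lG(V)$ is nonzero. By density, there is a trigonometric polynomial $W$ such that $\partial_W^lG\ne0$ on a ball around $V$. By Rolle's theorem, $G$ has at most $l$ zeros in this ball on each line parallel to $W$.
\end{proof}

Let $\mathcal S_n$ be the open set of the $V\in\A$ such that $\lambda_1(V)<\dots<\lambda_{n+1}(V)$. The functions $\lambda_1,\dots,\lambda_n$ are analytic on $\mathcal S_n$, and the classical perturbation formulas \cite{Kat} read
\begin{equation}\label{eq:pert}
\partial_W\lambda_j=\int Wf_j^2\,\dd x,\qquad\partial_W^2\lambda_j=-2\langle Q_j(Wf_j),Wf_j\rangle_{L^2}.
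\end{equation}
Here $Q_j$ is the compact operator on $L^2$ that vanishes on $f_j$ and inverts $L-\lambda_j$ on $f_j^\perp$.

\begin{lemma}\label{lem:simple}
The set $\A\setminus\mathcal S_n$ is negligible, and $\mathcal S_n$ is connected.
\end{lemma}

\begin{proof}
The set $\A\setminus\mathcal S_n$ is a countable union of sets
$$\mathcal D=\{\lambda_{j-1}<\lambda_j=\dots=\lambda_l<\lambda_{l+1}\},\qquad j<l,$$
where $\lambda_0=-\infty$. Let $V_*\in\mathcal D$. For $V$ near $V_*$, the spectral subspace associated with $\lambda_j,\dots,\lambda_l$ has a real orthonormal basis $h_1,h_2,\dots$ that depends analytically on $V$. The map
$$G(V)=\big(\langle Lh_1,h_1\rangle_{L^2}-\langle Lh_2,h_2\rangle_{L^2},\ \langle Lh_1,h_2\rangle_{L^2}\big)\in\R^2$$
vanishes on $\mathcal D$, and
$$\dd G(V_*)W=\Big(\int W(h_1^2-h_2^2)\,\dd x,\ \int Wh_1h_2\,\dd x\Big).$$
This differential is onto. Otherwise, after a rotation of $(h_1,h_2)$, we would have $h_1h_2=0$. One of these continuous eigenfunctions would then vanish on an open set, contradicting unique continuation. So there is a plane $\mathcal E$ of trigonometric polynomials such that $\dd G(V)|_{\mathcal E}$ is bijective for all $V$ in a closed ball around $V_*$. Let $\mathcal C$ be the set of zeros of $G$ in this ball. Countably many closed sets $\mathcal C$ of this kind cover $\A\setminus\mathcal S_n$.

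For any $Y\in\A$, the closed set $\mathcal C+[0,1]Y$ is negligible. Indeed, for each $V'\in\A$, the implicit function theorem shows that
$$\{(t,W)\in\R\times\mathcal E:V'+W-tY\in\mathcal C\}$$
is contained in a one dimensional submanifold. Its projection on the plane $\mathcal E$ is therefore a null set.

Taking $Y=0$ gives the first claim. Given $V_0,V_1\in\mathcal S_n$, take $Y=V_0-V_1$. There are points $V'$, arbitrarily close to $V_0$, that lie outside all the sets $\mathcal C+[0,1]Y$. The segment from $V'$ to $V'-Y$ is then contained in $\mathcal S_n$, and its endpoints are close to $V_0$ and $V_1$. Since $\mathcal S_n$ is open, it is connected.
\end{proof}

\subsection{Moving the eigenvalues}
For $\bm\in\Z^n\setminus\{0\}$, we set $F_{\bm}=\sum_{j=1}^n\bm_j\lambda_j$.

\begin{lemma}\label{lem:first}
The set $\{V\in\mathcal S_n:\dd F_{\bm}(V)=0\}$ is negligible.
\end{lemma}

\begin{proof}
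We first check that $F_{\bm}$ is not constant on $\A$. Take $n$ disjoint closed balls of $\T^d$ with the same small radius. Let $\mu<\mu'$ be the first two Dirichlet eigenvalues of such a ball, and let $0<c_1<\dots<c_n<\mu'-\mu$. Choose a smooth $\psi\ge0$ that vanishes exactly on the balls, and a smooth $W$ equal to $c_j$ on the $j$-th ball.

As $t\to\infty$, the eigenvalues of $-\Delta+W+t\psi$ converge to those of $-\Delta+W$ on the union of the balls, with Dirichlet conditions. Indeed, the upper bound follows from the min-max principle. The lower bound follows from Rellich's theorem, because the eigenfunctions are bounded in $H^1$ and their limits vanish outside the balls. Thus
$$F_{\bm}(W+t\psi)\longrightarrow\sum_{j=1}^n\bm_j(\mu+c_j),$$
and this limit is not constant with respect to $(c_1,\dots,c_n)$.

Since $F_{\bm}$ is continuous and $\mathcal S_n$ is dense, $F_{\bm}$ is not constant on $\mathcal S_n$. As $\mathcal S_n$ is connected, $\partial_{W_0}F_{\bm}\not\equiv0$ for some $W_0\in\A$. We conclude by Lemma \ref{lem:zero}.
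\end{proof}

The next lemma allows us to move the $\lambda_j(V)$ while the $V_\Lambda$ stay fixed.

\begin{lemma}\label{lem:second}
Let $V\in\mathcal S_n$ satisfy $\dd F_{\bm}(V)\ne0$, and let $\Lambda_1,\dots,\Lambda_l$ be proper lattices. There is a real trigonometric polynomial $W$ such that $W_{\Lambda_i}=0$ for all $i$ and $\partial_W^2F_{\bm}(V)\ne0$.
\end{lemma}

\begin{proof}
By \eqref{eq:pert}, $\varrho=\sum_j\bm_jf_j^2$ is not zero. Every real trigonometric polynomial is a difference of two squares, so there is one, say $\psi$, such that $\int\varrho\psi^2\,\dd x\ne0$. Choose $\xi\in\Z^d$ outside the linear spans of the $\Lambda_i$. For an integer $N\ge1$, set
$$W_N=2\psi\cos(N\xi\cdot x),\qquad\kappa=N|\xi|.$$
For large $N$, the Fourier support of $W_N$ meets none of the $\Lambda_i$.

Fix $j\le n$ and let $h_N=W_Nf_j$. Since $\psi f_j\in H^2$, we have
$$(L-\lambda_j)h_N=\kappa^2h_N+\kappa r_N,$$
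where
$$r_N=4\sin(N\xi\cdot x)\frac\xi{|\xi|}\cdot\nabla(\psi f_j)+O_{L^2}(\kappa^{-1}).$$
Both $h_N$ and $r_N$ are bounded and tend weakly to $0$ in $L^2$. Applying $Q_j$, we obtain
$$\kappa^2Q_jh_N=h_N-\langle h_N,f_j\rangle_{L^2}f_j-\kappa Q_jr_N.$$
Since $Q_j$ is compact, $Q_jr_N\to0$ in $L^2$, and hence $\kappa Q_jh_N\to0$ in $L^2$. Taking the scalar product of the last identity with $h_N$ gives
$$\kappa^2\langle Q_jh_N,h_N\rangle_{L^2}=\|h_N\|_{L^2}^2-\langle h_N,f_j\rangle_{L^2}^2-\langle r_N,\kappa Q_jh_N\rangle_{L^2}\longrightarrow2\int\psi^2f_j^2\,\dd x.$$
By \eqref{eq:pert}, $\kappa^2\partial_{W_N}^2F_{\bm}(V)\to-4\int\varrho\psi^2\,\dd x\ne0$. We take $W=W_N$ with $N$ large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:random}}
We show that the resonant potentials form a negligible set. Assume that $z_k^m\in G_k$ with $m\neq0$. A point of $\Sigma_k$ is either one of the $z_j$ with $j\ne k$, or an accumulation point of $\sigma(U)$. By Proposition \ref{prop:ess}, $V$ satisfies a relation
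\begin{equation}\label{eq:rel}
F_{\bm}(V)=p_0+\sum_{i=1}^lp_i\lambda_{j_i}(V_{\Lambda_i}),
\end{equation}
where the $p_i$ are integers, the $\Lambda_i$ are proper lattices, and $\bm\in\Z^n$ satisfies $\bm_k=m\ne0$. There are countably many such relations, and each defines a closed subset of $\A$. We fix one of them.

By Lemmas \ref{lem:simple} and \ref{lem:first}, it is enough to work near a point $V_*\in\mathcal S_n$ where $\dd F_{\bm}(V_*)\ne0$. Let $W$ be given by Lemma \ref{lem:second} at $V_*$. Then $\partial_W^2F_{\bm}\ne0$ on a ball around $V_*$, while the right-hand side of \eqref{eq:rel} is constant on every line parallel to $W$. So each of these lines contains at most two solutions of \eqref{eq:rel} in the ball. The set of solutions is therefore negligible, and the proof is complete.

\section{Global well-posedness and the return map}\label{sec:gwp}
It remains to prove Proposition \ref{prop:gwp}. This is where the Strichartz estimates are used.

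\subsection{Multilinear estimates}
Let $\mathcal If(t)=\int_0^te^{i(t-s)\Delta}f(s)\,\dd s$, and let $P_N$ be the projector on the Fourier modes $|\xi|\le N$. For $0<T\le1$, we denote by $X_T$ the Banach space of the $H^1$-valued continuous functions in the space $X^1([0,T))$ of Herr, Tataru and Tzvetkov \cite{HTT11}. We only use the following published properties, in which the constants do not depend on $T$.
\begin{enumerate}
\item[(X1)] We have $\sup_t\|u(t)\|_{H^1}\lesssim\|u\|_{X_T}$, $\|e^{it\Delta}\phi\|_{X_T}\lesssim\|\phi\|_{H^1}$ and $\|\mathcal If\|_{X_T}\lesssim\|f\|_{L^1([0,T);H^1)}$.
\item[(X2)] The $P_N$ have norm at most one on $X_T$ and converge strongly to the identity.
\item[(X3)] If $d=3$, then $\|\mathcal I(\tilde u_1\cdots\tilde u_5)\|_{X_T}\lesssim\prod_{j=1}^5\|u_j\|_{X_T}$, where each $\tilde u_j$ is $u_j$ or $\overline{u_j}$.
\item[(X4)] If $d=4$, then $\|\mathcal I(|u|^2u)\|_{X_T}\lesssim\|u\|_{X_T}^3$.
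\end{enumerate}
For (X1), see \cite[Section 2]{HTT11}. Property (X2) holds because the norm of $X^1$ is a weighted $\ell^2$ sum over the Fourier modes. The estimates (X3) and (X4) are consequences of the scale invariant Strichartz estimates; see \cite[Proposition 4.1]{HTT11} and \cite[Section 4]{KV16} respectively.

The constant function $1$ is a free solution. So, for $d=3$, the cubic estimate follows from (X3) by taking two factors equal to $1$. For $d=2$, we use the subspace of the three dimensional space made of the functions independent of $x_3$. In all cases, by polarization, $u\mapsto\mathcal I(g(u))$ is a continuous polynomial map on $X_T$ that vanishes to third order at the origin.

\subsection{Proof of Proposition \ref{prop:gwp}}\leavevmode

\step{Step 1: local solutions.} By (X1), $\|\mathcal I(Vu)\|_{X_T}\lesssim T\|V\|_\A\|u\|_{X_T}$. We fix $T$ so that this operator has norm at most $1/4$. If $\phi$ is small in $\Hs$, the map
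$$\Gamma(u)=e^{it\Delta}\phi-i\mathcal I\big(Vu+g(u)\big)$$
is a $\frac12$-contraction on a small ball of $X_T$. Its fixed point $u$ solves \eqref{NLS} and satisfies $\|u\|_{X_T}\lesssim\|\phi\|$. By the implicit function theorem, $u$ depends smoothly on $\phi$. Subtracting the linear equation gives
$$\|u-e^{-itL}\phi\|_{X_T}\lesssim\|\phi\|^3.$$

\step{Step 2: conservation laws.} The map $P_N\Gamma$ is a contraction on the same ball. Its fixed point $u^N$ solves the Galerkin approximation of \eqref{NLS}, which preserves the mass and the energy, and hence preserves
$$E(u)=\|u\|^2+\int_{\T^d}\Big(\frac a2|u|^4+\frac b3|u|^6\Big)\dd x.$$
By (X2),
$$\|u^N-u\|_{X_T}\le2\|P_Nu-u\|_{X_T}\longrightarrow0.$$
The functional $E$ is continuous on $\Hs$ by the Sobolev embedding, so it is constant along $u$. Moreover $E(u)=\|u\|^2+O(\|u\|^4)$ near the origin. We can therefore iterate Step 1 indefinitely, in both time directions, and \eqref{eq:norm} holds.

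\step{Step 3: the return map.} The map $\Psi$ is a composition of finitely many local flows. So it is smooth, and $\Psi(u)=Uu+O(\|u\|^3)$. Let $v,w$ be the derivatives of $u$ with respect to the initial datum in two directions. They belong to $C(H^1)\cap C^1(H^{-1})$ and solve $i\partial_tv=A(t)v$, where $A(t)=L+\dd g(u(t))$. The operator $A(t):H^1\to H^{-1}$ is bounded, and it is symmetric for the pairing $\langle v,w\rangle=\Re\int v\overline w\,\dd x$, being half the Hessian of the energy. Hence
$$\frac{\dd}{\dd t}\Omega(v,w)=\langle A(t)v,w\rangle-\langle v,A(t)w\rangle=0.$$
Thus $\Psi$ is symplectic. \qed

\end{document}
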